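\documentclass[12pt]{amsart}

\usepackage{amssymb, enumerate}
\usepackage{hyperref}

\newcommand \la{\lambda}
\newcommand \ve{\varepsilon}
\newcommand \id{\mathrm{id}}
\newcommand \br{\mathbb{R}}
\newcommand \Ker{\operatorname{Ker}}
\newcommand \End{\operatorname{End}}
\newcommand \Hom{\operatorname{Hom}}
\newcommand \Ric{\operatorname{Ric}}
\newcommand \Span{\operatorname{Span}}
\newcommand \Tr{\operatorname{Tr}}
\newcommand \dive{\operatorname{div}}
\newcommand \ad{\operatorname{ad}}
\newcommand \Ad{\operatorname{Ad}}
\newcommand \diag{\operatorname{diag}}
\newcommand \g{\mathfrak g}
\newcommand \n{\mathfrak n}
\newcommand \m{\mathfrak m}
\newcommand \z{\mathfrak z}
\newcommand \ig{\mathfrak i}
\newcommand \kg{\mathfrak k}
\newcommand \lv{\mathfrak l}
\newcommand \pg{\mathfrak p}
\newcommand \qg{\mathfrak q}
\newcommand \cg{\mathfrak c}
\newcommand \<{\langle}
\renewcommand \>{\rangle}

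\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\begin{document}

\title{Lie groups and solvmanifolds of nonpositive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which solvable Lie groups carry a left-invariant metric of nonpositive Ricci curvature. More generally, let $G$ be a connected Lie group with Levi subgroups of finite centre and without compact normal subgroups of positive dimension, and let $K$ be a maximal compact subgroup. We prove that $G$ acts properly, cocompactly and isometrically on some Riemannian manifold with $\Ric \le 0$ if and only if $G/K$ has an invariant metric with $\Ric \le 0$, and we give an exact algebraic criterion for this. It is a finite system of linear inequalities attached to the abelian ideals of the Lie algebra, in which equality is permitted precisely for the ideals having a complementary subalgebra.
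\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A sign condition on the curvature of an invariant metric is an algebraic condition on the transitive group, and one would like to know what this condition is. For the sectional curvature the answer is classical. Heintze \cite{Hei} found the homogeneous spaces of negative curvature, and Azencott and Wilson \cite{AW} those of nonpositive curvature. For the Ricci curvature, the positive case is due to Milnor \cite{Mil} and Berestovskii \cite{Ber}, and Ricci-flat homogeneous spaces are flat \cite{AK}.

Nikolayevsky and Nikonorov \cite{NN} asked which solvable Lie groups have a left-invariant metric with $\Ric<0$. They gave a necessary condition and a sufficient condition, and settled the cases of abelian, Heisenberg and standard filiform nilradicals. Further nilradicals were treated in \cite{Nik, Gut}, and the problem was related to the moment map in \cite{DL, LW}. Recently Li \cite{Li} showed that the mean curvature vector of such a metric has positive trace on every nonzero abelian ideal. The condition $\Ric \le 0$, which is the Ricci counterpart of the problem of Azencott and Wilson, has been understood for unimodular solvable groups \cite{Dot}, and we know of no criterion beyond that case. The usual tool, degeneration of the Lie bracket, does not apply to it, because the condition is not open.

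The same questions make sense without transitivity. In dimensions at least three there is no topological obstruction to negative Ricci curvature \cite{Loh}, but there are obstructions to symmetry. Beyond Bochner's theorem and its extension in \cite{Ron}, B\"ohm and Lafuente \cite{BL1, BL2} proved that a connected unimodular Lie group acting effectively, properly and cocompactly by isometries on a manifold with $\Ric<0$ is semisimple.

In this paper we answer the following question: \emph{which Lie groups act transitively, or cocompactly, on a manifold of nonpositive Ricci curvature?}

For an ideal $\ig$ of a real Lie algebra $\g$ and $Y \in \g$, put $\tau_\ig(Y)=\Tr(\ad_Y)_{|\ig}$. We say that $\ig$ \emph{splits} if $\g=\cg\oplus\ig$ for some subalgebra $\cg$.

\begin{definition*}
An element $Y \in \g$ is \emph{admissible} if $\tau_\ig(Y) \ge 0$ for every abelian ideal $\ig$ of $\g$, and every abelian ideal with $\tau_\ig(Y)=0$ splits.
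\end{definition*}

Each $\tau_\ig$ is a sum of traces on composition factors of the adjoint module. Thus only finitely many forms $\tau_\ig$ occur, and the admissible elements are the solutions of a finite system of linear inequalities, some of them strict.

\begin{theorem}\label{t:main}
Let $G$ be a connected Lie group with Lie algebra $\g$. Suppose that $G$ has no compact normal subgroup of positive dimension and that its Levi subgroups have finite centre. Let $K$ be a maximal compact subgroup of $G$. The following are equivalent.
\begin{enumerate}[{\rm (a)}]
  \item The space $G/K$ has a $G$-invariant metric with $\Ric \le 0$.
  \item The group $G$ acts properly, cocompactly and isometrically on a connected Riemannian manifold with $\Ric \le 0$.
  \item Either $\g$ is unimodular and all its abelian ideals split, or $\g$ has an admissible element $Y$ with $\Tr \ad_Y>0$.
\end{enumerate}
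\end{theorem}

The action in (b) may have singular orbits, and the dimension of the manifold is arbitrary. So giving up homogeneity produces no new groups. The hypothesis on the centre holds for all linear groups. Both hypotheses hold for a simply connected solvable group, for which $K$ is trivial.

\begin{corollary}\label{c:solv}
A solvable Lie group has a left-invariant metric of nonpositive Ricci curvature if and only if its Lie algebra satisfies condition {\rm (c)}.
\end{corollary}

The proof rests on a structure theorem, which isolates the part of the nilradical responsible for zero curvature. Given $Y \in \g$, the \emph{slope} of a nonzero $\g$-module $W$ is the trace of $Y$ on $W$ divided by $\dim W$. We call $W$ \emph{stable} if all its nonzero proper submodules have larger slope.

\begin{theorem}\label{t:struct}
Let $Y$ be an admissible element of a real Lie algebra $\g$ with nilradical $\n$. Then $\tau_W(Y)\ge 0$ for every ideal $W \subset \n$ of $\g$, and among such ideals with $\tau_W(Y)=0$ there is a largest one, $V$. The ideal $V$ is abelian, it splits, and it is a direct sum of stable modules of slope zero.
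\end{theorem}

For the metric we construct, the Ricci tensor vanishes on $V$ and is negative definite on the orthogonal complement of $V$ in $\n$. If $Y=0$ is admissible, then $V=\n$ and stable means irreducible. This gives the following extension of the results on unimodular groups quoted above.

\begin{corollary}\label{c:unim}
A unimodular group $G$ as in Theorem~\ref{t:main} satisfies {\rm (a)} and {\rm (b)} if and only if the nilradical of $\g$ is abelian, splits, and is a completely reducible $\g$-module.
\end{corollary}

Such metrics need not be Ricci-flat: the group $\mathrm{Sol}$ has a metric of Ricci signature $(-,0,0)$. (The quotation of \cite{Dot} in \cite[Theorem~1]{NN} should be amended accordingly; only the non-existence of metrics with $\Ric<0$ is used there.)

The opposite extreme $V=0$ gives strict negativity for solvable groups, again with or without transitivity.

\begin{theorem}\label{t:neg}
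Let $G$ be a nontrivial simply connected solvable Lie group. Then $G$ has a left-invariant metric with $\Ric<0$ if and only if it acts properly, cocompactly and isometrically on a connected Riemannian manifold with $\Ric<0$. This happens if and only if some $Y \in \g$ satisfies $\tau_\ig(Y)>0$ for all nonzero abelian ideals $\ig$.
\end{theorem}

Corollary~\ref{c:solv} is not obtained from Theorem~\ref{t:neg} by relaxing the inequalities, as two examples show. First, take an orthonormal basis $Y,X_1,X_2,Z$ with
\begin{equation*}
[Y,X_1]=-X_1, \quad [Y,X_2]=2X_2, \quad [Y,Z]=Z, \quad [X_1,X_2]=2Z.
\end{equation*}
Then $\Ric=\diag(-6,0,-6,0)$. The abelian ideal $\Span(X_1,Z)$ has zero trace and splits. This group has no left-invariant metric with $\Ric<0$. Second, let $\g=\br Y \ltimes \br^3$, where $\ad_Y$ is the direct sum of the block $(1)$ and a nilpotent $2\times 2$ Jordan block. All the traces $\tau_\ig(Y)$ are nonnegative, and $\g$ degenerates to the Lie algebra of $\br H^2\times\br^2$. Yet the centre does not split, so there is no metric with $\Ric \le 0$.

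For the standard filiform nilradical $L_l$, $l \ge 4$, let $\la$ and $\iota$ be the traces on its centre and on its abelian ideal of codimension one. By \cite[Theorem~4]{NN}, negative Ricci curvature is equivalent to $\la(Y)>0$ and $\iota(Y)>0$ for some $Y$. Exactly one wall of this cone is attained.

\begin{corollary}\label{c:fili}
A solvable Lie algebra with nilradical $L_l$, $l \ge 4$, has an inner product with $\Ric\le0$ if and only if $\la(Y)>0$ and $\iota(Y)\ge0$ for some $Y$.
\end{corollary}

Several ideas in the proofs come from elsewhere. Lemma~\ref{l:stable} is a variant of King's theorem on stable representations \cite{Kin}. Deducing semistability of tensor products from distinguished metrics is standard for vector bundles \cite{Kob}, and its use for Lie brackets imitates the Harder--Narasimhan filtration of an adjoint bundle \cite{HN, AB}. The volume density of orbits is used as in \cite{Ron, BL1}, and the Ricci operator of a nilpotent Lie algebra is viewed as a moment map, following Lauret \cite{Lau}.

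Section~\ref{s:pre} contains preliminaries, and Theorem~\ref{t:struct} is proved in Section~\ref{s:ideals}. The implication (a)$\Rightarrow$(b) of Theorem~\ref{t:main} is trivial; (b)$\Rightarrow$(c) is proved in Section~\ref{s:nec} and (c)$\Rightarrow$(a) in Section~\ref{s:suf}. Section~\ref{s:appl} contains the remaining proofs, and Section~\ref{s:q} lists what we leave open.

\section{Preliminaries}
\label{s:pre}

For operators on a Euclidean space, $A^t$ is the adjoint, $A^s=\frac12(A+A^t)$, and $\<A,B\>=\Tr AB^t$. If $E$ is symmetric, with an orthonormal eigenbasis $\{e_a\}$ and eigenvalues $E_a$, and $A_{ab}=\<Ae_b,e_a\>$, then
\begin{equation}\label{eq:comm}
\<[A,A^t],E\>=\sum\nolimits_{a,b} A_{ab}^2\,(E_a-E_b).
\end{equation}

\subsection{The Ricci tensor}
\label{ss:ric}

Let $G$ be as in Theorem~\ref{t:main} and let $\n$ be the nilradical of $\g$. If $X \in \n$ is tangent to a compact subgroup, then $\ad_X$ is both semisimple and nilpotent. So $X$ is central, and the closure of $\exp \br X$ is a compact normal subgroup. Hence
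\begin{equation}\label{eq:free}
\text{no nonzero element of $\n$ is tangent to a compact subgroup of $G$.}
\end{equation}

Let $\lv=\kg_\lv\oplus\pg$ be a Cartan decomposition of a Levi subalgebra. The connected subgroup with Lie algebra $\kg_\lv$ is compact, by the assumption on the centre. Maximal compact subgroups are connected and conjugate, so we may assume that the Lie algebra $\kg$ of $K$ contains $\kg_\lv$. We have $\g/\n=\lv\oplus\z$, with $\z$ the centre of $\g/\n$. By \eqref{eq:free}, $\kg$ embeds in $\g/\n$. By the maximality of $\kg_\lv$, its image is $\kg_\lv\oplus\z_c$ for some subspace $\z_c \subset \z$. Choose a complement $\z'$ to $\z_c$ in $\z$, and let $\m$ be the preimage of $\pg\oplus\z'$ in $\g$. Then $\m$ is $K$-invariant, and
\begin{equation}\label{eq:red}
\g=\kg\oplus\m, \qquad [\m,\m]_\m\subset\n\subset\m, \qquad \kg\cap([\g,\g]+\n)=\kg_\lv,
\end{equation}
where subscripts denote the components in $\kg\oplus\m$.

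Invariant metrics on $G/K$ correspond to $K$-invariant inner products on $\m$. Put $\chi(X)=\Tr\ad_X$ and define the mean curvature vector $H\in\m$ by $\<H,Z\>=\chi(Z)$ for $Z \in \m$. Let $S(Z)$ be the symmetric part of the operator $[Z,\cdot\,]_\m$ on $\m$. For an orthonormal basis $\{e_i\}$ of $\m$, formula \cite[7.38]{Bes} reads
\begin{equation}\label{eq:ric}
\Ric(Z,Z)=-\|S(Z)\|^2+\tfrac14\sum\nolimits_{i,j}\<[e_i,e_j]_\m,Z\>^2-\<[H,Z]_\m,Z\>-\kappa(Z,Z).
\end{equation}
Here $\kappa(Z,Z)$ is the trace of the operator $[Z,[Z,\cdot\,]_\kg]$ on $\m$. This operator vanishes on $\n$, and on $\m/\n$ it has the same trace as $(\ad_{Z_\pg}^2)_{|\pg}$, where $Z_\pg$ is the $\pg$-component of the image of $Z$. Thus $\kappa$ is positive semidefinite, and its kernel is the preimage of $\z'$.

Now consider a nilpotent Lie bracket $\mu$ on a Euclidean space. Put $\|\mu\|^2=\sum_{i,j}\|\mu(e_i,e_j)\|^2$ and $E.\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$. The Ricci operator $\Ric_\mu$ satisfies, for symmetric $E$ and in an orthonormal eigenbasis of $E$,
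\begin{equation}\label{eq:nil}
\<\Ric_\mu,E\>=\tfrac14\<E.\mu,\mu\>=\tfrac14\sum\nolimits_{i,j,k}(\mu_{ij}^k)^2(E_k-E_i-E_j).
\end{equation}
In particular, $\Tr\Ric_\mu=-\frac14\|\mu\|^2$, and for every derivation $N$ of $\mu$,
\begin{equation}\label{eq:der}
\<\Ric_\mu,[N,N^t]\>=\tfrac14\|N^t.\mu\|^2\ge0.
\end{equation}

\subsection{Stable modules}
\label{ss:stable}

\begin{lemma}\label{l:stable}
Let a compact group $K$ act linearly on a nonzero real vector space $W$, and let $A_1,\dots,A_r,B\in\End(W)$. Suppose that $K$ commutes with $B$, and that conjugation by any element of $K$ transforms the tuple $(A_j)$ by an orthogonal $r\times r$ matrix. Put $\sigma=\Tr B/\dim W$. Suppose that every subspace $0\ne W'\ne W$ invariant under $K$ and all the $A_j$ is $B$-invariant and satisfies $\Tr B_{|W'}>\sigma\dim W'$. Then $W$ has a $K$-invariant inner product such that
\begin{equation}\label{eq:HE}
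\tfrac12\sum\nolimits_j[A_j,A_j^t]-B^s=-\sigma\,\id.
\end{equation}
\end{lemma}

\begin{proof}
Fix a $K$-invariant inner product. Let $\mathcal E$ be the space of traceless symmetric operators commuting with $K$. For $E\in\mathcal E$, let $F(E)$ be the left-hand side of \eqref{eq:HE} plus $\sigma\,\id$, computed for the operators $e^EA_je^{-E}$ and $e^EBe^{-E}$. Then $F(E)\in\mathcal E$. If $F(E)=0$, the inner product $\<e^E\cdot,e^E\cdot\>$ has the required property.

Let $\|E\|=1$, and put $c_{ab}=\sum_j(A_j)_{ab}^2$ in an eigenbasis of $E$. By \eqref{eq:comm},
\begin{equation*}
\<F(sE),E\>=\tfrac12\sum\nolimits_{a,b}c_{ab}(E_a-E_b)e^{2s(E_a-E_b)}-\Tr(BE),
\end{equation*}
which is nondecreasing in $s$. If $c_{ab}\ne0$ for some pair with $E_a>E_b$, it tends to $+\infty$. Otherwise, for every $x$, the sum $W_x$ of the eigenspaces of $E$ with eigenvalues at most $x$ is invariant under $K$ and the $A_j$, and the limit equals
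\begin{equation*}
-\Tr(BE)=\int_{\min E_a}^{\max E_a}\big(\Tr B_{|W_x}-\sigma\dim W_x\big)\,dx>0.
\end{equation*}
By monotonicity and compactness, there is a single $s>0$ such that $\<F(sE),E\>>0$ for all unit $E\in\mathcal E$. So $F$ has a zero, by Brouwer's theorem.
\end{proof}

\begin{lemma}\label{l:tensor}
Fix $Y\in\g$. If $W$ and $W'$ are stable $\g$-modules of slopes $\sigma$ and $\sigma'$, then every nonzero quotient of $W\otimes W'$ has slope at most $\sigma+\sigma'$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:stable} to $W$ and to $W'$, with $K$ trivial, the $A_j$ representing a fixed basis of $\g$, and $B$ representing $Y$. The left-hand side of \eqref{eq:HE} is additive under tensor products, so \eqref{eq:HE} holds on $W\otimes W'$ with the constant $\sigma+\sigma'$. Let $E$ be the orthogonal projection onto a submodule. Then $\<[A_j,A_j^t],E\>\ge0$ by \eqref{eq:comm}. Pairing \eqref{eq:HE} with $E$, we find that every nonzero submodule has slope at least $\sigma+\sigma'$. Since this is the slope of $W\otimes W'$, the claim follows.
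\end{proof}

\section{Abelian ideals: proof of Theorem~2}
\label{s:ideals}

In this section all ideals are ideals of $\g$ contained in $\n$, and we write $\tau_W$ for $\tau_W(Y)$.

Suppose that some ideal has negative slope. Among the ideals of the smallest slope $\sigma<0$, take one, $W$, of the smallest dimension. It is stable. The ideal $[W,W]$ is a quotient of $W\otimes W$. If it were nonzero, its slope would be at most $2\sigma<\sigma$ by Lemma~\ref{l:tensor}. So $W$ is abelian, which contradicts the admissibility of $Y$. Thus $\tau_W\ge0$ for all ideals $W$.

Let $V$ be maximal among the abelian ideals with $\tau_V=0$. It splits, so $\g=\cg\oplus V$ for a subalgebra $\cg$. Any submodule $V'\subset V$ with $\tau_{V'}=0$ is an abelian ideal, and so has a complementary subalgebra $\cg'$. The subspace $\cg'\cap V$ is normalised by $\cg'$ and by $V'$, so it is a submodule of $V$ complementary to $V'$. By induction, $V=\bigoplus_i V_i$, where the $V_i$ are stable of slope zero.

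We claim that
\begin{equation}\label{eq:pos}
\tau_W>0 \quad\text{for every ideal $W$ with } V\subsetneq W\subset\n.
\end{equation}
Otherwise, take a minimal such $W$ with $\tau_W=0$. Then $W/V$ is stable of slope zero. The image of $[W,W]$ in $W/V$ is a quotient of $(W/V)\otimes(W/V)$, and it is a proper submodule because $W$ is nilpotent. By Lemma~\ref{l:tensor} and stability, it is zero. Hence $[W\cap\cg,W\cap\cg]\subset V\cap\cg=0$. In the same way, $[W,V_i]$ is a proper submodule of $V_i$ and a quotient of $(W/V)\otimes V_i$, so it is zero. Therefore $W=(W\cap\cg)\oplus V$ is abelian, contrary to the maximality of $V$. This proves \eqref{eq:pos}.

Finally, if $\tau_W=0$, then $\tau_{W+V}=-\tau_{W\cap V}\le0$, so $W\subset V$ by \eqref{eq:pos}. \qed

\section{Cocompact actions: necessity in Theorem~1}
\label{s:nec}

Let $G$ act properly, cocompactly and isometrically on a connected Riemannian manifold $M$ with $\Ric\le0$. We identify elements of $\g$ with their Killing fields.

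Let $\ig$ be a nonzero abelian ideal with basis $\{U_a\}$. We have $\ig\subset\n$, and the isotropy groups are compact. So by \eqref{eq:free} the fields $U_a$ are linearly independent at every point. Put $u_\ig=\frac12\log\det\<U_a,U_b\>$. This is a smooth function on $M$, and a change of basis only adds a constant to it. For $g\in G$,
\begin{equation}\label{eq:equiv}
u_\ig(gx)=u_\ig(x)-\log\det(\Ad_g)_{|\ig}.
\end{equation}

\begin{lemma}\label{l:boch}
We have $\Delta u_\ig\ge0$, with strict inequality if $\Ric<0$. If $\Delta u_\ig\equiv0$, then $\ig$ splits.
\end{lemma}

\begin{proof}
Take the $U_a$ to be orthonormal at $x$. Let $\{h_i\}$ be a local orthonorm frame of the distribution $\mathcal H$ orthogonal to the orbits of $\ig$. The fields $U_a$ commute and their inner products are constant along these orbits. So $\nabla_{U_b}U_a=-\frac12\nabla\<U_a,U_b\>$, and this vector lies in $\mathcal H$. Using Bochner's formula $\frac12\Delta\|U\|^2=\|\nabla U\|^2-\Ric(U,U)$ and the skew-symmetry of $\nabla U_a$, we get at $x$
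\begin{align*}
\Delta u_\ig&=\sum\nolimits_a\big(\|\nabla U_a\|^2-\Ric(U_a,U_a)\big)-2\sum\nolimits_{a,b}\|\nabla_{U_b}U_a\|^2\\
&=\tfrac14\sum\nolimits_{a,i,j}\<[h_i,h_j],U_a\>^2-\sum\nolimits_a\Ric(U_a,U_a).
\end{align*}
This gives the inequalities, and shows that $\mathcal H$ is integrable if $\Delta u_\ig\equiv0$.

In that case, let $\cg=\{X\in\g: X(x)\in\mathcal H_x\}$, a linear complement to $\ig$. Since $\ig$ is an ideal, $G$ preserves the foliation tangent to $\mathcal H$, and every $X\in\g$ projects to the local leaf space. So a field from $\cg$ is tangent to the whole local leaf through $x$. Therefore $\cg$ is a subalgebra.
\end{proof}

The next lemma replaces the divergence theorem on $M/G$, which may be singular. Put $a(g)=\det\Ad_g$.

\begin{lemma}\label{l:div}
Let $Z$ be a vector field on $M$ such that $Z(gx)=a(g)\,g_*Z(x)$ for all $g\in G$ and $x\in M$. If $\dive Z\ge0$, then $\dive Z\equiv0$.
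\end{lemma}

\begin{proof}
Let $dg$ be a right Haar measure. The action is proper and cocompact, so there is a smooth compactly supported function $\varphi\ge0$ with $\int_G\varphi(gx)\,dg=1$ for all $x$. Inversion takes $dg$ to the left Haar measure $a(g)^{-1}dg$. Hence we also have $\int_Ga(g)^{-1}\varphi(g^{-1}y)\,dg=1$ for all $y$. Substituting $y=gx$, we obtain
\begin{align*}
-\int_M\varphi\dive Z&=\int_G\int_M\varphi(gx)\,(Z\varphi)(x)\,dx\,dg\\
&=\int_M\varphi(y)\,Z\Big(\int_Ga(g)^{-1}\varphi(g^{-1}\,\cdot\,)\,dg\Big)(y)\,dy=0.
\end{align*}
So $\dive Z$ vanishes on the set $\{\varphi>0\}$. This set meets every orbit, and the zero set of $\dive Z$ is $G$-invariant.
\end{proof}

\begin{proof}[Proof of {\rm (b)}$\Rightarrow${\rm (c)}]
Suppose first that $\g$ is unimodular. By \eqref{eq:equiv}, the field $\nabla u_\ig$ is $G$-invariant. By Lemmas~\ref{l:boch} and~\ref{l:div}, every abelian ideal splits.

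Now let $\chi\ne0$. Choose nonzero abelian ideals $\ig_1,\dots,\ig_k$ representing all the forms $\tau_\ig$, taking a representative which does not split whenever there is one. Suppose that no admissible $Y$ has $\chi(Y)>0$. By Motzkin's theorem of the alternative, there are $c_0,\dots,c_k\ge0$ such that
\begin{equation*}
c_0\chi+\sum\nolimits_{j=1}^kc_j\tau_{\ig_j}=0,
\end{equation*}
and either $c_0>0$, or $c_j>0$ for some $\ig_j$ which does not split. The function $u=\sum_jc_ju_{\ig_j}$ is subharmonic. As $G$ is connected, \eqref{eq:equiv} gives $u(gx)=u(x)+c_0\log a(g)$.

If $c_0=0$, then $u$ is $G$-invariant. It attains its maximum and is therefore constant. So $u_{\ig_j}$ is harmonic whenever $c_j>0$, and all such $\ig_j$ split by Lemma~\ref{l:boch}, a contradiction.

If $c_0>0$, then Lemma~\ref{l:div} applies to $Z=\nabla e^{u/c_0}$, since
\begin{equation*}
\dive Z=e^{u/c_0}\big(c_0^{-1}\Delta u+c_0^{-2}\|\nabla u\|^2\big)\ge0.
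\end{equation*}
Hence $u$ is constant and $a\equiv1$, which contradicts $\chi\ne0$.
\end{proof}

\section{Construction of the metric: sufficiency in Theorem~1}
\label{s:suf}

Assume (c). Let $Y=0$ if $\g$ is unimodular, and otherwise let $Y$ be admissible with $\chi(Y)>0$. Let $V=\bigoplus_iV_i$ be given by Theorem~\ref{t:struct}. We first construct the inner product on a complement to $V$, where we have strict inequalities to work with. We then solve an equation on $V$ exactly.

\subsection{The complement}
\label{ss:comp}

There is a subalgebra $\cg$ complementary to $V$ and containing $\kg$. Indeed, complementary subalgebras are the kernels of the projections $\varpi:\g\to V$ satisfying
\begin{equation*}
\varpi[X,X']=[X,\varpi X']+[\varpi X,X'].
\end{equation*}
These projections form a nonempty affine space, so by averaging we find a $K$-equivariant one. Equivariance implies that $\varpi(\kg)$ is central in $\g$. By Whitehead's lemma, $\varpi(\lv)\subset[\lv,V]$, and this subspace contains no nonzero central element. So $\varpi(\kg_\lv)=0$. By \eqref{eq:red}, there is a linear map from $\g$ to the central elements of $V$ which vanishes on $[\g,\g]+\n$ and agrees with $\varpi$ on $\kg$. Subtracting it from $\varpi$ gives a projection of the same kind which vanishes on $\kg$.

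Put $\m_0=\m\cap\cg$ and $\n_0=\n\cap\cg$. Then $\cg=\kg\oplus\m_0$, $\m=\m_0\oplus V$, and $[\m_0,\m_0]_\m\subset\n_0$. By \eqref{eq:pos},
\begin{equation}\label{eq:pos0}
\Tr(\ad_Y)_{|W}>0\quad\text{for every nonzero ideal $W\subset\n_0$ of $\cg$.}
\end{equation}
The forms $\tau_\ig$, $\chi$ and the traces in \eqref{eq:pos0} vanish on $\kg+\n+[\g,\g]$. So we may assume that $Y$ lies in $\m_0$ and projects to $\z'$. After averaging, we may also assume that $Y$ is fixed by $K$. Then $[Y,\cg]\subset\n_0$, and $\br Y+\n_0\subset\Ker\kappa$.

For a $K$-invariant inner product on $\m_0$, denote by $\Ric^\chi$ the form \eqref{eq:ric} computed for $\cg=\kg\oplus\m_0$, but with $H\in\m_0$ dual to the restriction of the character $\chi$ of $\g$. In Sections~\ref{ss:one} and~\ref{ss:high} we find such an inner product with
\begin{equation}\label{eq:goal}
H=\chi(Y)Y,\qquad \Ric^\chi\le0,\qquad \Ric^\chi \text{ negative definite on }\n_0.
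\end{equation}

If $\n_0=0$, then $\Ric^\chi=-\kappa$ for every such inner product. Any one will do if $\chi=0$; otherwise we choose one for which $Y$ is a unit vector orthogonal to $\Ker\chi$. Since $\n_0=0$ in the unimodular case, we may now assume that $\n_0\ne0$ and $b:=\chi(Y)>0$.

\subsection{The rank one subalgebra}
\label{ss:one}

Let $\m_1=\br Y\oplus\n_0$, and let $\mu$ be the bracket of $\n_0$. Write $A=(\ad_Y)_{|\n_0}=D+N$, where $D$ is the real semisimple part of $A$. Then $D$ and $N$ are commuting derivations, they commute with $K$, and $N$ has purely imaginary spectrum.

Given an inner product on $\n_0$, extend it to $\m_1$ so that $Y$ is a unit vector orthogonal to $\n_0$. Let $\rho$ be the form \eqref{eq:ric} of the Lie algebra $\m_1$, with $H=bY$ and $\kappa=0$. For $U\in\n_0$,
\begin{equation}\label{eq:rho}
\begin{gathered}
\rho(Y,Y)=-\|A^s\|^2,\qquad \rho(Y,U)=-\<A^s,(\ad_U)_{|\n_0}\>,\\
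\rho_{|\n_0}=\Ric_\mu+\tfrac12[A,A^t]-bA^s.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:one}
For some $K$-invariant inner product on $\n_0$, the form $\rho$ is negative definite.
\end{lemma}

\begin{proof}
\emph{Step 1. Every nonzero $D$-invariant ideal $W$ of $\n_0$ has $\Tr D_{|W}>0$.} The ratio $\Tr D_{|W}/\dim W$ takes finitely many values; let $\sigma$ be the smallest. The function $\Tr D_{|W}-\sigma\dim W$ is nonnegative, and the sum of its values at $W+W'$ and $W\cap W'$ equals the sum of its values at $W$ and $W'$. So there is a largest ideal $W$ with the ratio $\sigma$. It is preserved by every automorphism of $\n_0$ commuting with $D$.

Let $\cg^0$ be the kernel of the real semisimple part of $\ad_Y$ on $\cg$. Since $[Y,\cg]\subset\n_0$, we have $\cg=\cg^0+\n_0$. The action of $\cg^0$ on $\n_0$ commutes with $D$. So $W$ is an ideal of $\cg$, and $\sigma>0$ by \eqref{eq:pos0}. Fix $\ve$ with $0<\ve<b\sigma$.

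\smallskip
\emph{Step 2. A minimisation problem.} Fix a $K$-invariant inner product on $\n_0$ for which $D$ is symmetric. Let $\mathcal G$ be the group of invertible operators commuting with $K$ and $D$. For $h\in\mathcal G$, put $\mu_h=h\mu(h^{-1}\cdot,h^{-1}\cdot)$ and $N_h=hNh^{-1}$. Passing to $(\mu_h,N_h)$ is the same as passing to the inner product $\<h\cdot,h\cdot\>$. For $\eta>0$, let
\begin{equation*}
\Phi(h)=\tfrac18\|\mu_h\|^2+\tfrac14\|N_h\|^2+\tfrac1{2\eta}\Tr\big((hh^t)^\eta\big)-\sum\nolimits_\la(b\la-\ve)\log|\det h_\la|,
\end{equation*}
where $h_\la$ is the restriction of $h$ to the $\la$-eigenspace of $D$.

Let $E\ne0$ be a symmetric operator commuting with $K$ and $D$. The function $\Phi(e^{sE})$ is a sum of a linear function of $s$ and of exponentials with nonnegative coefficients, so it is convex. We claim that it tends to $+\infty$ as $s\to+\infty$. This is clear if $E$ has a positive eigenvalue, or if $\mu_{ij}^k\ne0$ for some triple with $E_k>E_i+E_j$. Otherwise $E_k\le E_j$ whenever $\mu_{ij}^k\ne0$. So for $x>0$, the sum $W_x$ of the eigenspaces of $E$ with eigenvalues at most $-x$ is a $D$-invariant ideal. The linear term is then
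\begin{equation*}
s\int_0^\infty\big(b\Tr D_{|W_x}-\ve\dim W_x\big)\,dx,
\end{equation*}
and its coefficient is positive by Step~1. This proves the claim.

By convexity, the compactness of the unit sphere and the polar decomposition, $\Phi$ attains its minimum on $\mathcal G$ at some $h=e^E$ with $E$ symmetric. Differentiate at this point using \eqref{eq:nil}. Since all the operators below are symmetric and commute with $K$ and $D$, we obtain
\begin{equation}\label{eq:crit}
\Ric_{\mu_h}+\tfrac12[N_h,N_h^t]-bD=-\ve\,\id-\Psi,\qquad \Psi=e^{2\eta E}.
\end{equation}

\smallskip
\emph{Step 3. The limit $\eta\to0$.} Below, $C$ denotes constants independent of $\eta$. Let $\Gamma$ be the symmetric operator equal to $i$ on the orthogonal complement of the $(i+1)$-st term of the lower central series of $\mu_h$ in the $i$-th term. Then $\id\le\Gamma\le(\dim\n_0)\,\id$. By \eqref{eq:nil} and \eqref{eq:comm}, both $\<\Ric_{\mu_h},\Gamma\>$ and $\<[N_h,N_h^t],\Gamma\>$ are nonnegative. Pairing \eqref{eq:crit} with $\Gamma$ gives $\Tr\Psi\le C$. Taking the trace of \eqref{eq:crit} then gives $\|\mu_h\|\le C$.

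Next, pair \eqref{eq:crit} with $F=[N_h,N_h^t]$. We have $\Tr F=0$ and $\<D,F\>=0$. By \eqref{eq:der} and \eqref{eq:comm}, in an eigenbasis of $E$,
\begin{equation*}
\tfrac12\|F\|^2\le-\<\Psi,F\>=\sum\nolimits_{i,j}N_{ij}^2\,e^{-2(E_j-E_i)}\big(e^{2\eta E_j}-e^{2\eta E_i}\big).
\end{equation*}
The terms with $E_j\le E_i$ are nonpositive. If $x=2(E_j-E_i)>0$, the corresponding term is at most $N_{ij}^2\,\eta\,xe^{-x}\Tr\Psi$. Hence $\|F\|^2\le C\eta$.

It follows that $N_h$ stays bounded as $\eta\to0$, since otherwise $N_h/\|N_h\|$ would accumulate at a nonzero normal nilpotent operator. Every accumulation point of $N_h$ is normal with imaginary spectrum, and so is skew-symmetric. Thus $N_h^s\to0$.

Now substitute $A=D+N_h$ in \eqref{eq:rho}. We have $[A,A^t]=F$. Moreover, $\Tr(D\ad_U)=0$ on $\n_0$, because $D$ preserves the lower central series and $\ad_U$ shifts it. Since $\mu_h$ is bounded, we obtain, as $\eta\to0$,
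\begin{equation*}
\rho(Y,Y)\to-\|D\|^2<0,\qquad \rho(Y,\cdot\,)_{|\n_0}\to0,\qquad \rho_{|\n_0}\le-\ve\,\id-bN_h^s.
\end{equation*}
So $\rho$ is negative definite for small $\eta$.
\end{proof}

\subsection{The remaining directions}
\label{ss:high}

The form $\Ric^\chi$ may be degenerate on $\m_0$, so it is not enough to make its off-diagonal entries small. We make them vanish.

Fix an inner product on $\m_1$ for which $\rho<0$, as in Lemma~\ref{l:one}. Let $\qg$ be a $K$-invariant complement to $\n_0$ in $\m_0\cap\Ker\chi$, so that $\m_0=\m_1\oplus\qg$. Let $\{X_i\}$ be an orthonormal basis for some $K$-invariant inner product on $\qg$. For $\zeta\in\Hom_K(\qg,\m_1)$, let $\psi$ be the $\n_0$-component of $\zeta$. For $\delta>0$, extend the inner product from $\m_1$ to $\m_0$ by declaring the vectors $\delta(X_i+\psi X_i)$ to be orthonormal and orthogonal to $\m_1$. This inner product is $K$-invariant, and $H=bY$.

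For $X\in\qg$, the vector $Z=X+\zeta X$ is orthogonal to $\n_0$, and hence to $[\m_0,\m_0]_\m$. So by \eqref{eq:ric},
\begin{equation}\label{eq:hor}
\Ric^\chi(Z,Z)=-\|S(Z)\|^2-\kappa(Z,Z)\le0.
\end{equation}
Polarising \eqref{eq:ric}, we also get, for $W\in\m_1$,
\begin{equation}\label{eq:mixed}
-\Ric^\chi(Z,W)=\beta(Z,W)+\tfrac12\delta^2\sum\nolimits_i\<[Z,X_i+\psi X_i]_\m,[W,X_i+\psi X_i]_\m\>,
\end{equation}
where
\begin{equation*}
\beta(Z,W)=\<S_1(Z),S_1(W)\>+\tfrac12b\<[Y,Z],W\>,
\end{equation*}
and $S_1(Z)$ is the symmetric part of $(\ad_Z)_{|\m_1}$. The bilinear form $\beta$ depends on neither $\delta$ nor $\zeta$. For nonzero $W\in\m_1$,
\begin{equation*}
2\beta(W,W)\ge\|S_1(W)\|^2+b\<[Y,W],W\>\ge-\rho(W,W)>0.
\end{equation*}
So $\beta$ is nondegenerate on $\m_1$.

The right-hand side of \eqref{eq:mixed}, as a function of $X$ and $W$, defines a polynomial map $\br\times\Hom_K(\qg,\m_1)\to\Hom_K(\qg,\m_1^*)$ of the variables $(\delta,\zeta)$. At $\delta=0$ this map is affine in $\zeta$, with invertible linear part. By the implicit function theorem, it has a zero $\zeta(\delta)$ for all small $\delta$, and $\zeta(\delta)$ stays bounded as $\delta\to0$.

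For this choice, the subspace $\{X+\zeta X: X\in\qg\}$ is a complement to $\m_1$, orthogonal to it with respect to $\Ric^\chi$. On this complement we have \eqref{eq:hor}. On $\m_1$ we have $\Ric^\chi=\rho+O(\delta^2)$, which is negative definite for small $\delta$. This proves \eqref{eq:goal}.

\subsection{The abelian ideal}
\label{ss:flat}

Let $\{f_j\}$ be an orthonormal basis of $\m_0$ for an inner product satisfying \eqref{eq:goal}. Put $A_Z=(\ad_Z)_{|V}$. A subspace of $V_i$ invariant under $K$ and all the $A_{f_j}$ is a $\g$-submodule. The module $V_i$ is stable of slope zero with respect to $Y$, and $H$ is a positive multiple of $Y$ (both vanish in the unimodular case). So Lemma~\ref{l:stable} applies to each $V_i$, with $B=A_H$. Taking the orthogonal sum, we get a $K$-invariant inner product on $V$ such that
\begin{equation}\label{eq:V}
\tfrac12\sum\nolimits_j[A_{f_j},A_{f_j}^t]=A_H^s.
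\end{equation}

Equip $\m=\m_0\oplus V$ with the orthogonal sum of the two inner products. Its mean curvature vector is $H$. The map equal to $\id$ on $\cg$ and to $-\id$ on $V$ is an automorphism of $\g$ which preserves $\kg$, $\m$ and the inner product. Hence $\Ric(\m_0,V)=0$. By \eqref{eq:ric} and \eqref{eq:V},
\begin{equation}\label{eq:final}
\begin{gathered}
\Ric_{|V}=\tfrac12\sum\nolimits_j[A_{f_j},A_{f_j}^t]-A_H^s=0,\\
\Ric(Z,Z)=\Ric^\chi(Z,Z)-\|A_Z^s\|^2\le0\quad\text{for }Z\in\m_0.
\end{gathered}
\end{equation}
Thus $\Ric\le0$, and $\Ric$ is negative definite on $\n_0$. This completes the proof of Theorem~\ref{t:main}. \qed

\section{Proofs of Theorem~3 and the corollaries}
\label{s:appl}

Corollary~\ref{c:solv} is Theorem~\ref{t:main} for the simply connected group with the given Lie algebra.

\begin{proof}[Proof of Corollary~\ref{c:unim}]
If all abelian ideals split, apply Theorem~\ref{t:struct} with $Y=0$. Conversely, suppose that $\n$ is abelian and completely reducible, and that $\g=\cg\oplus\n$ for a subalgebra $\cg$. An abelian ideal $\ig\subset\n$ has an invariant complement $\n'$ in $\n$, and then $\cg\oplus\n'$ is a subalgebra complementary to $\ig$.
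\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:neg}]
\textbf{Necessity.} Let $G$ act properly, cocompactly and isometrically on a manifold with $\Ric<0$, and suppose that there is no $Y$ as in the theorem. By Gordan's theorem of the alternative, $\sum_jc_j\tau_{\ig_j}=0$ for some nonzero abelian ideals $\ig_j$ and some $c_j>0$. Then $\sum_jc_ju_{\ig_j}$ is $G$-invariant by \eqref{eq:equiv}, and strictly subharmonic by Lemma~\ref{l:boch}. This is impossible at a point of maximum.

\smallskip
\textbf{Sufficiency.} The element $Y$ is admissible, and $V=0$ in Theorem~\ref{t:struct}. So $\chi(Y)=\tau_\n(Y)>0$, and the construction of Section~\ref{s:suf} applies, with $K$ trivial and $\n_0=\n$.

The condition $\rho<0$ is open. By \cite[Lemma~2]{NN}, for a dense set of inner products on a real vector space, a given solvable linear Lie algebra contains no nonzero skew-symmetric operator. So in Section~\ref{ss:high} we may start with an inner product on $\n$ for which $\rho<0$ and no nonzero $(\ad_Z)_{|\n}$, $Z\in\g$, is skew-symmetric.

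For the resulting metric, a vector $Z$ in the kernel of $\Ric$ is of the form $X+\zeta X$. So it is orthogonal to $\n$, and $S(Z)=0$ by \eqref{eq:hor}. Hence $Z$ centralises $\n$. In a solvable Lie algebra the centraliser of the nilradical lies in the nilradical, so $Z=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:fili}]
The nonzero brackets of $L_l$ are $[X_1,X_i]=X_{i+1}$ for $2\le i<l$. Every derivation is triangular in this basis, with diagonal entries $a,d,d+a,\dots,d+(l-2)a$ (see \cite[Section~5]{NN}). The nonzero abelian ideals of $\g$ are $\ig_k=\Span(X_k,\dots,X_l)$, $2\le k\le l$, and $\iota=\tau_{\ig_2}$, $\la=\tau_{\ig_l}$. For $k>2$, the form $\tau_{\ig_k}$ is a nonnegative combination of $\la$ and $\iota$ in which $\la$ has a positive coefficient. The same is true of
\begin{equation*}
\chi=\tfrac{2}{l-2}\,\la+\big(1-\tfrac{2}{(l-1)(l-2)}\big)\iota.
\end{equation*}

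The ideal $\ig_l$ does not split, as it is central in $\n$ and lies in $[\n,\n]$. So the inequalities $\la(Y)>0$ and $\iota(Y)\ge0$ are necessary. If both are strict, then (c) holds.

Suppose that $\la(Y)>0=\iota(Y)$, so that $a>0>d$ for $\ad_Y$. If $\dim\g/\n=2$, then $a$ and $d$ are independent forms on $\g$, and another choice of $Y$ makes both inequalities strict. Otherwise $\g=\br Y\oplus\n$, and it remains to check that $\ig_2$ splits. Write $[Y,X_1]=aX_1+w$ with $w\in\ig_2$. Since $[X_1,\ig_2]=\ig_3$ and $d\ne a$, there are $u,v\in\ig_2$ such that $w+[Y,v]-av-[X_1,u]=0$. Then $\Span(Y+u,X_1+v)$ is a complementary subalgebra.
\end{proof}

\section{Open questions}
\label{s:q}

\begin{enumerate}
  \item
  Theorem~\ref{t:main} concerns the maximal compact isotropy. For a smaller isotropy group, and in particular for left-invariant metrics on a non-solvable group, it shows only that (c) is necessary. It is not sufficient: a nonzero compact semisimple ideal is one obstruction. We do not know whether $\mathrm{SL}(2,\mathbb C)$ has a left-invariant metric with $\Ric\le0$. The same question for $\Ric<0$ goes back to \cite{DLM}.

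  \item
  The proof of (b)$\Rightarrow$(c) does not use the assumption on the centre of the Levi subgroups. Which groups whose Levi subgroups have infinite centre, such as the universal covers of $\mathrm{SU}(n,1)$, act properly and cocompactly on a manifold with $\Ric\le0$?

  \item
  Suppose that a solvable Lie algebra satisfies (c). Which dimensions of the kernel of $\Ric$ occur among its inner products with $\Ric\le0$?
\end{enumerate}

\end{document}
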